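\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title[]{Conformal welding of critical Gaussian multiplicative chaos to Lebesgue measure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the circle homeomorphism generated by critical ($\gamma=2$) Gaussian multiplicative chaos is almost surely the conformal welding of a Jordan curve. The curve is conformally removable, and hence unique up to M\"obius maps. This extends to the critical point the theorem proved by Astala, Jones, Kupiainen and Saksman for $\gamma\in(0,2)$. We also show that their curves converge uniformly, in probability, to the critical curve as $\gamma\to2$.
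\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
Conformal welding builds a planar curve by gluing two disks along a homeomorphism of their boundaries. Let $\TT=\mathbb R/\mathbb Z$, let $\DD$ be the unit disk, and let $\DD^*$ be its exterior in the Riemann sphere. A finite measure $\nu$ on $\TT$ with no atoms and full support defines the homeomorphism $\phi_\nu(x)=\nu([0,x])/\nu(\TT)$ of $\TT$.

\begin{definition}
A \textbf{welding} of $\nu$ is a Jordan curve $\Gamma\subseteq\mathbb C$, together with conformal maps $F_+$ from $\DD$ onto its interior and $F_-$ from $\DD^*$ onto its exterior, such that
\begin{equation}\label{eq:weld}
F_-(e^{2\pi ix})=F_+(e^{2\pi i\phi_\nu(x)})\quad\text{for all}\quad x\in\TT.
\end{equation}
It is \textbf{normalized} if $F_+(0)=0$ and $F_-(z)=z+O(1)$ as $z\to\infty$. The curve $\Gamma$ is \textbf{conformally removable} if every homeomorphism of the sphere which is conformal off $\Gamma$ is a M\"obius map.
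\end{definition}

A welding whose curve is conformally removable is unique up to M\"obius maps. If $\phi_\nu$ is quasisymmetric, then a welding exists and $\Gamma$ is a quasicircle \cite{LV}. In general both existence and uniqueness can fail.

\textbf{The subcritical regime.} Let $h$ be the Gaussian free field (GFF) on $\TT$, that is, the centered Gaussian field with covariance $-2\log|e^{2\pi ix}-e^{2\pi iy}|$. For $\gamma\in(0,2)$, let $\nu_\gamma$ be the Gaussian multiplicative chaos $\exp(\frac\gamma2h-\frac{\gamma^2}8\EE[h^2])\,dx$. The map $\phi_{\nu_\gamma}$ is not quasisymmetric. Nevertheless, Astala, Jones, Kupiainen and Saksman proved the following (their parameter is $\beta=\gamma/\sqrt2$).

\begin{theorem}[\cite{AJKS}]\label{thm:ajks}
Fix $\gamma\in(0,2)$. Almost surely, $\nu_\gamma$ has a unique normalized welding $(\Gamma^\gamma,F^\gamma_+,F^\gamma_-)$, and both maps are H\"older continuous up to the boundary.
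\end{theorem}

Sheffield \cite{She} showed that gluing two independent quantum surfaces with the same $\gamma\in(0,2)$ produces SLE$_{\gamma^2}$. The method of \cite{AJKS} was extended to two independent chaos measures with small parameters in \cite{KMcS,BK}.

\textbf{The critical regime.} The measures $\nu_\gamma$ tend to zero as $\gamma\to2$. The \emph{critical chaos} was constructed in \cite{DRSV}, and by \cite{APS,Pow} it is given by the limit in probability
\[
\nu_2=\lim_{\gamma\uparrow2}(2-\gamma)^{-1}\nu_\gamma .
\]
Holden and Powell \cite{HP} extended Sheffield's theorem to $\gamma=2$, and the resulting curve, SLE$_4$, was shown to be conformally removable in \cite{KMS}. In those works the curve is known in advance. No such description is available in the setting of Theorem~\ref{thm:ajks}, where one of the two disks carries Lebesgue measure.

The closest earlier result in that setting is due to Tecu \cite{Tec}. He welds a modified chaos, whose parameter depends on the scale and increases slowly to the critical value. That measure is not $\nu_2$, which was constructed only afterwards. To the best of our knowledge, both existence and uniqueness of a welding of $\nu_2$ have remained open.

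\subsection{Main result}

\begin{theorem}\label{thm:main}
Almost surely, $\nu_2$ has a unique normalized welding $(\Gamma^2,F^2_+,F^2_-)$, and $\Gamma^2$ is conformally removable. Moreover, for each $\alpha\in(0,1)$ there is a random $C<\infty$ such that
\begin{equation}\label{eq:modulus}
|F^2_+(z)-F^2_+(w)|\le C\exp\Big(-\Big(\log\frac2{|z-w|}\Big)^{\alpha}\Big)\quad\text{for all}\quad z,w\in\overline\DD .
\end{equation}
\end{theorem}

The conclusion of Theorem~\ref{thm:ajks} cannot hold unchanged at $\gamma=2$. If $F_-$ is H\"older continuous, then the Beurling estimate gives $\nu(A)\le C|A|^c$ for all arcs $A$, whereas critical chaos is carried by a set of Hausdorff dimension zero \cite{BKNSW}. We do not determine whether $F_+^2$ is H\"older continuous.

The proof also identifies the critical curve as the limit of the subcritical ones.

\begin{corollary}\label{cor:main}
As $\gamma\uparrow2$, we have
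\[
\sup_{\DD}|F_+^\gamma-F_+^2|+\sup_{\DD^*\setminus\{\infty\}}|F_-^\gamma-F_-^2|\to0\quad\text{in probability}.
\]
\end{corollary}

\subsection{Basic notation}
We write $\NN=\{1,2,\dots\}$ and $s_+=\max\{s,0\}$. The distance on $\TT$ is $|x-y|$, and $|A|$ is the Lebesgue measure of $A$. Unless we say otherwise, $c,C\in(0,\infty)$ are deterministic constants which may change from line to line. In the phrase ``a.s.\ for all large $J$'', the threshold for $J$ may be random.

For a continuous function $u$ on $\TT$, we set $\En(u)=\sum_{m\in\mathbb Z}|m||\widehat u(m)|^2$. Then $2\pi\En(u)$ is the Dirichlet integral of the harmonic extension of $u$ to $\DD$, or to $\DD^*$. Also, $\En(u)$ is comparable to $\iint|u(x)-u(y)|^2|x-y|^{-2}dx\,dy$.

\subsection{Outline}
We obtain the welding as a limit of quasisymmetric weldings. Compactness comes from the following estimate, which says that arcs of small mass have small capacity in the glued surface.

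\begin{proposition}\label{prop:test}
Almost surely, the following holds for $\nu=\nu_2$, each $\alpha\in(0,1)$ and all sufficiently small $\delta>0$. For every arc $A$ with $\nu(A)\le\delta$, there is a Lipschitz function $u$ on $\TT$ such that
\begin{equation}\label{eq:test}
u\ge1\ \text{on}\ A,\qquad\int_\TT u\,dx\le\frac34,\qquad\En(u)+\En(u\circ\phi_\nu^{-1})\le(\log\delta^{-1})^{-\alpha}.
\end{equation}
\end{proposition}

Our starting point is the pair of estimates used by Kavvadias \cite{Kav}, following Ding and Gwynne \cite{DG}, to control the Liouville quantum gravity metric as $\gamma\to2$. Let $X_n$ be the field at scale $e^{-n}$, and let $V_n=2n-X_n$ be its distance to the critical barrier. The arc of length $e^{-n}$ around $x$ typically has mass about $e^{-V_n(x)}$.

\textbf{First key estimate.} In a union bound, the irregularity allowed at a point should be measured against its distance to the barrier, and not against $n$. Lemma~\ref{lem:crude} is our version of this principle from \cite{Kav,DG}.

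\textbf{Second key estimate.} The minimum of $V_n$ grows at least like $\log n$. Hence only $e^{O(J)}$ scales matter for masses larger than $e^{-J}$.

\textbf{Conclusion of the proof.} We fix a root $(N,x_0)$ with $V_N(x_0)$ of order $J$. Let $f(x)$ be the minimum of $V$ along the path which goes from the root up to the scale $|x-x_0|$ and then down to $x$. The superlevel sets of $f$ can consist of many arcs. This lets $f$ bypass the near-atoms of the critical measure, and it replaces the concentric annuli of \cite{AJKS}.

The main new step is a summed form of the first key estimate, in which the running minimum of $V$ plays the role of the barrier. It shows that, after a small set of levels is discarded, $f$ has energy $J^{1+o(1)}$ in both parameterizations of the circle. Since $f$ has height of order $J$, this gives \eqref{eq:test}.

Several ingredients have precedents. Limits of approximate weldings were studied in \cite{Ham,Bis}, and energy bounds on both sides of a seam appear in \cite{LR,KMS}. Our count of the records of $V$ is related to the exponential tail for the number of absorbed particles in branching Brownian motion \cite{BBHM}.

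\textbf{Outline of Section~\ref{sec:proof}.} Section~\ref{sec:barrier} contains the first key estimate and lower bounds on masses. In Section~\ref{sec:min} we construct $f$ and prove the summed estimate. In Section~\ref{sec:energy} we prove Proposition~\ref{prop:test}, and in Section~\ref{sec:end} we deduce the main results.

\section{Preliminaries}

\subsection{Gaussian free field and critical chaos}
Fix a smooth even function $\rho\ge0$, supported in $[-1/8,1/8]$, with $\int\rho^2=1$, and set $k=\rho*\rho$. Let $(X_n)_{n\ge0}$ be the centered Gaussian fields on $\TT$ with
\[
\EE[X_n(x)X_m(y)]=2\int_0^{n\wedge m}k(e^s|x-y|)\,ds .
\]
Set $V_n=2n-X_n$ and $Y_n=V_n-V_{n-1}$. The \emph{layers} $Y_n$ are independent smooth fields, and $Y_n(x)$ has law $N(2,2)$. The restrictions of $Y_n$ to sets at distance at least $e^{1-n}/4$ are independent. For non-integer $t$, we define $V_t$ by \emph{linear interpolation}.

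Let $X=\lim X_n$, and for $\gamma<2$ let $\mu_\gamma=\lim\exp(\frac\gamma2X_n-\frac{\gamma^2}4n)\,dx$. On short arcs, $X$ is a $\star$-scale invariant field, so the following results apply.

\begin{theorem}[\cite{DRSV} for (1) and (2); \cite{Pow} for (3), see also \cite{APS}]\label{thm:gmc}\leavevmode
\begin{enumerate}
\item A.s., $V_ne^{n-V_n}dx$ converges weakly to a finite measure $\mu$ with no atoms and full support.
\item A.s., $\inf_{n\in\NN,\,x\in\TT}\big(V_n(x)-\frac14\log n\big)>-\infty$.
\item There is $c_*>0$ such that $\overline\mu_\gamma:=c_*(2-\gamma)^{-1}\mu_\gamma$ converges weakly in probability to $\overline\mu_2:=\mu$ as $\gamma\uparrow2$.
\end{enumerate}
\end{theorem}

In particular, a.s.\ for all large $J$,
\begin{equation}\label{eq:horizon}
V_n(x)>3J\quad\text{for all}\quad n\ge e^{13J},\ x\in\TT .
\end{equation}

We compare $h$ and $X$ by an elementary case of the decomposition in \cite{JSW}. For $m\neq0$, the $m$th Fourier coefficient of $X$ has variance $2|m|^{-1}\int_0^{|m|}\widehat k>0$. This differs from $|m|^{-1}$, the corresponding variance for $h$, by a rapidly decaying term. By rescaling the coefficients we can therefore couple the fields so that $h-X$ is smooth. In this coupling,
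\begin{equation}\label{eq:density}
(2-\gamma)^{-1}\nu_\gamma=c_\gamma e^{\gamma(h-X)/2}\,\overline\mu_\gamma\quad\text{and}\quad\nu_2=c_2e^{h-X}\mu,
\end{equation}
where $c_\gamma>0$ is deterministic and continuous in $\gamma\in(0,2]$.

Divide $\TT$ into $\lceil4e^m\rceil$ equal arcs, called the \emph{cells of generation $m$}. Their length lies between $e^{-m}/5$ and $e^{-m}/4$. Define $\mu_\gamma^{(m)}$ by
\begin{equation}\label{eq:factor}
\overline\mu_\gamma=\exp\big(\tfrac\gamma2X_m-(1+\tfrac{\gamma^2}4)m\big)\,\mu_\gamma^{(m)},\qquad\text{so that}\qquad\mu=e^{-V_m}\mu_2^{(m)}.
\end{equation}
The measure $\mu_\gamma^{(m)}$ is determined by the layers $Y_n$ with $n>m$; for $\gamma=2$ this holds because $(V_n-V_m)/V_n\to1$ uniformly. By scaling, its mass on an arc of length $e^{-m}/5$ has the law of $\overline\mu_\gamma([0,1/5])$.

By Theorem~\ref{thm:gmc}, there are $z_0>0$ and $\gamma_0<2$ such that this mass is at least $z_0$ with probability at least $1/2$ for all $\gamma\in[\gamma_0,2]$. Among any $M$ cells of generation $m$, we can choose at least $M/5$ with mutual distances at least $e^{-m}/4$. Hence, for $\gamma\in[\gamma_0,2]$ and distinct cells $Q_1,\dots,Q_M$ of generation $m$,
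\begin{equation}\label{eq:cells}
\PP\big[\mu^{(m)}_\gamma(Q_j)<z_0\text{ for all }j\,\big|\,Y_1,\dots,Y_m\big]\le2^{-M/5}.
\end{equation}

\subsection{Rooted measures}
A \emph{root} is a pair $(N,x_0)\in\NN\times\TT$. Let $\PP_{N,x_0}$ be the probability measure with density $e^{N-V_N(x_0)}$ with respect to $\PP$. By the Cameron--Martin theorem, the layers remain independent under $\PP_{N,x_0}$. For $n\le N$, the layer $Y_n$ is shifted by $-2\int_{n-1}^nk(e^s|\cdot-x_0|)\,ds$. Thus $Y_n(x_0)$ has law $N(0,2)$, and the shift vanishes at distance $e^{-n}$ or more from $x_0$.

Let $S_n(x;r)=\sup_{|y-x|\le re^{-n}}(|Y_n(y)|+e^{-n}|Y_n'(y)|)$. By scaling and the Borell--TIS inequality, there is $\theta_0>0$ such that $\exp(2\theta_0S_n(x;9)^2)$ has bounded expectation, uniformly in $n$ and $x$, under $\PP$ and under all the $\PP_{N,x_0}$. We set
\begin{equation}\label{eq:xi}
K=2/\theta_0,\qquad\xi_n(x;r)=K+1+S_n(x;r).
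\end{equation}
Then $\exp(\theta_0\xi_n(x;r)^2)$ has expectation at most a constant $C_*$ under all these measures, for $r\le9$.

\subsection{Removability}

\begin{theorem}[\cite{JS}, see also \cite{JM}]\label{thm:js}
Let $F$ map $\DD$ conformally onto the interior of a Jordan curve $\Gamma$.
\begin{enumerate}
\item If $F$ satisfies the bound \eqref{eq:modulus} for some $\alpha>1/2$, then $\Gamma$ is conformally removable.
\item If $F$ is H\"older continuous, then $\Gamma$ has zero area, and every continuous function on $\mathbb C$ which is smooth with finite Dirichlet integral off $\Gamma$ belongs to $W^{1,2}_{\mathrm{loc}}(\mathbb C)$.
\end{enumerate}
\end{theorem}

\section{Proof of the main result}\label{sec:proof}

\subsection{Estimates in terms of the distance to the barrier}\label{sec:barrier}
Set $\overline G_n(x)=\sum_{m=1}^ne^{m-n}\xi_m(x;8)$. Then
\begin{equation}\label{eq:grad}
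|Y_n(y)|\le\overline G_n(x)\quad\text{and}\quad|V_n'(y)|\le e^n\overline G_n(x)\quad\text{whenever}\quad|y-x|\le e^{-n}.
\end{equation}

\begin{lemma}\label{lem:crude}
A.s.\ for all large $v\in\NN$, we have $\overline G_n(x)\le(v+V_n(x)_+)^{2/3}$ for all $1\le n\le e^v$ and $x\in\TT$.
\end{lemma}

\begin{proof}
Let $Q$ be a cell of generation $n$ with center $x_Q$, and let $O=\sum_{m\le n}e^{m-n}\xi_m(x_Q;9)$. For $x\in Q$ we have $\overline G_n(x)\le O$ and $|V_n(x)-V_n(x_Q)|\le O$. If the bound fails somewhere in $Q$, then $O>v^{2/3}$ and $V_n(x_Q)\le O^{3/2}+O$. The probability of this is at most
\[
\EE\big[e^{O^{3/2}+O-V_n(x_Q)};O>v^{2/3}\big]=e^{-n}\,\EE_{n,x_Q}\big[e^{O^{3/2}+O};O>v^{2/3}\big]\le Ce^{-n-cv^{4/3}},
\]
because $O$ has a uniform Gaussian tail. Sum over $Q$ and $n\le e^v$, and apply the Borel--Cantelli lemma.
\end{proof}

\begin{lemma}\label{lem:mass}
A.s.\ for all large $v\in\NN$, the following hold.
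\begin{enumerate}
\item Let $1\le m\le e^v$ and $0\le j\le v$ be integers. If an arc $A$ contains $v^2$ cells of generation $m$ on which $V_m\le j$, then $\mu(A)\ge z_0e^{-j}$.
\item If $1\le n\le e^{v/2}$ and $V_n(x)\le v/4$, then every arc $A\ni x$ with $|A|\ge\exp(-n-v^{1/5})$ has $\mu(A)\ge z_0e^{-v}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The number of cells on which $V_m\le j$ is at most $5e^j\int e^{m-V_m}dx$, which has mean $5e^j$. List these cells in cyclic order. The list is determined by $Y_1,\dots,Y_m$, so \eqref{eq:cells} applies to each run of $v^2$ consecutive entries. By \eqref{eq:factor}, the claim fails with probability at most $5(v+1)e^{2v}2^{-v^2/5}$, which is summable.

(2) Let $d=\lfloor v^{1/4}\rfloor$ and $|y-x|\le e^{-n}$. By Lemma~\ref{lem:crude} and \eqref{eq:grad}, $V_n(y)\le v/2$. If $m\le n+d$ and $V_{m-1}(y)\le v$, the same estimates give $Y_m(y)\le(2v+Y_m(y)_+)^{2/3}$, and so $Y_m(y)\le(3v)^{2/3}$. Since $d(3v)^{2/3}\le v/2$, induction gives $V_{n+d}(y)\le v$. The arc $A$ contains at least $v^2$ cells of generation $n+d$ within distance $e^{-n}$ of $x$, so (1) applies.
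\end{proof}

\begin{lemma}\label{lem:poly}
There is $b<\infty$ such that the random variables $\sup_A|A|^b/\overline\mu_\gamma(A)$, with the supremum taken over arcs, are a.s.\ finite and tight for $\gamma\in[\gamma_0,2]$.
\end{lemma}

\begin{proof}
By the Dudley and Borell--TIS inequalities, $\max|X_{2n}|\le Cn$ outside an event of probability $e^{-n}$. A cell of generation $n$ contains at least $ce^n$ cells of generation $2n$. By \eqref{eq:factor} and \eqref{eq:cells}, every cell of generation $n$ therefore has $\overline\mu_\gamma$-mass at least $z_0e^{-Cn}$, outside an event of probability $e^{-n}+Ce^n2^{-ce^n}$. This bound is summable in $n$ and uniform in $\gamma$.
\end{proof}

\subsection{The running minimum seen from a root}\label{sec:min}
Fix a root $(N,x_0)$. For $x\in\TT$ and $s\in[0,N]$, set
\[
t(x)=\min\Big\{N,\log\frac1{|x-x_0|}\Big\},\qquad a(x)=\lceil t(x)\rceil,\qquad\ell(s)=\min_{t\in[s,N]}V_t(x_0).
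\]
Note that $1\le a(x)\le N$, and that $n\le a(x)$ implies $|x-x_0|\le e^{1-n}$. For integers $n\ge0$, define
\begin{equation}\label{eq:fn}
f_n(x)=\min\Big\{\ell(t(x)\wedge n),\ \min_{t\in[t(x)\wedge n,\,n]}V_t(x)\Big\},\qquad D_n(x)=V_n(x)-f_n(x)\ge0 .
\end{equation}
Each $f_n$ is Lipschitz and at most $V_N(x_0)$, and $f_0$ is constant. For $n>a(x)$ we have
\begin{equation}\label{eq:rec}
f_n(x)=\min\{f_{n-1}(x),V_n(x)\},\qquad D_n(x)=(D_{n-1}(x)+Y_n(x))_+ .
\end{equation}
By Theorem~\ref{thm:gmc}(2), all the $f_n$ with $n$ large coincide with one function $f$.

We measure the irregularity of the field, and its excess over the allowance given by $D$, as follows:
\begin{align*}
\xi_n(x)&=\xi_n(x_0;4),&\eta_n(x)&=(\xi_n(x)^2-KD_n(x_0))_+&&\text{if }1\le n\le a(x),\\
\xi_n(x)&=\xi_n(x;1),&\eta_n(x)&=(\xi_n(x)^2-KD_{n-1}(x))_+&&\text{if }n>a(x).
\end{align*}
We then set
\[
G_n(x)=\sum_{m=1}^ne^{m-n}\xi_m(x),\qquad H_n(x)=1+\sum_{m=1}^ne^{3(m-n)/2}\eta_m(x).
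\]
We have $G_n\le\overline G_n$, and \eqref{eq:grad} holds with $G_n$ in place of $\overline G_n$. If $n\le a(x)$, then $\eta_n$, $G_n$ and $H_n$ take the same values at $x$ as at $x_0$. Finally, let $\sigma=\sum_ne^n\delta_n\otimes dx$ on $\NN\times\TT$, and let
\[
R=\{(n,x)\in\NN\times\TT:f_n(x)\ne f_{n-1}(x)\}
\]
be the set of \emph{records}. The goal of this subsection is the following lemma.

\begin{lemma}\label{lem:root}
A.s.\ for all large $J\in\NN$, for every $x_*\in\TT$ there is a root with $N<e^{13J}$, $V_N(x_0)\le3J$, $f(x_*)\ge J$, and
\begin{equation}\label{eq:summed}
\sigma(R)+\int(H-1)\,d\sigma+\int_\TT e^f\,d\mu\le CJ .
\end{equation}
\end{lemma}

We first record some deterministic facts.

\begin{lemma}\label{lem:det}
For every root, $n\in\NN$ and $x\in\TT$, the following hold.
\begin{enumerate}
\item $|f_n(x)-f_{n-1}(x)|+|D_n(x)-D_{n-1}(x)|\le CG_n(x)$.
\item If $n\le a(x)$, then $|D_n(x)-D_n(x_0)|\le8G_n(x_0)$. If in addition $(n,x)\in R$, then $D_n(x_0)\le4G_n(x_0)$.
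\item $G_n(x)^2\le C(D_n(x)+H_n(x))$.
\item If $(n,x)\in R$, then $D_n(x)\le CG_n(x)$ and $G_n(x)^2\le CH_n(x)$.
\item For a.e.\ $x$, we have $|f_n'(x)|\le Ce^nG_n(x)$ if $(n,x)\in R$, and $f_n'(x)=f_{n-1}'(x)$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n>a(x)$, then (1) follows from \eqref{eq:rec}. Suppose that $n\le a(x)$. The numbers $V_t(y)$ with $t\in[n-1,n]$ and $y\in\{x,x_0\}$ are all within $4G_n(x_0)$ of $V_n(x_0)=\ell(n)+D_n(x_0)$. Each of $f_{n-1}(x)$ and $f_n(x)$ is the minimum of $\ell(n)$ and some of these numbers. So both are within $4G_n(x_0)$ of $\ell(n)$, and both equal $\ell(n)$ if $D_n(x_0)>4G_n(x_0)$. This proves (1) and (2).

For (3), we drop $x$ from the notation. By (1), (2) and the definition of $\eta_m$,
\[
\xi_m^2\le KD_m+CG_m+\eta_m .
\]
Let $P^2=\sum_{m\le n}e^{3(m-n)/2}\xi_m^2$. For $m\le n$ we have $\xi_m\le e^{3(n-m)/4}P$, and hence $G_m\le Ce^{3(n-m)/4}P$. By (1), also $D_m\le D_n+Ce^{3(n-m)/4}P$. Summing the displayed inequality with the weights $e^{3(m-n)/2}$ gives $P^2\le C(D_n+P+H_n)$. Since $H_n\ge1$ and $G_n\le CP$, we obtain (3).

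If $(n,x)\in R$ and $n>a(x)$, then $D_n(x)=0$. Together with (2), this gives the first claim of (4). The second then follows from (3).

For (5), recall that two Lipschitz functions have the same derivative a.e.\ on the set where they agree. This handles the case $(n,x)\notin R$, and also the case of a record with $n>a(x)$, where $f_n(x)=V_n(x)$. If $n\le a(x)$, we use \eqref{eq:fn}. The function $t(\cdot)\wedge n$ is $e^n$-Lipschitz and takes values in $(n-1,n]$ near $x$. For $t\in[n-1,n]$ and $|y-x_0|\le4e^{-n}$, the function $V_t(y)$ is $G_n(x)$-Lipschitz in $t$ and $e^nG_n(x)$-Lipschitz in $y$. The bound follows.
\end{proof}

We will build two supermartingales, one along the ray above the root and one away from it. They use the functions
\[
g(s)=(K_1+s-e^{-s/2})e^{-s}\quad(s\ge0),\qquad p(s)=\begin{cases}-e^{-s/2},&s\ge0,\\-1+s/2,&s<0,\end{cases}
\]
where $K_1>1$ is a constant chosen in the next proof. Note that $se^{-s}\le g(s)\le Ce^{-3s/4}$.

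\begin{lemma}\label{lem:step}
There are $K_1>1$ and $\theta,\theta'>0$ with the following property. Let $D\ge0$, let $(Y,\xi)$ be a random pair with $\EE e^{\theta_0\xi^2}\le C_*$, and let $\eta=(\xi^2-KD)_+$.
\begin{enumerate}
\item If $Y\sim N(2,2)$, then $\EE\exp\big(\theta[e\,g((D+Y)_+)-g(D)]+\theta'\eta\big)\le1$.
\item If $Y\sim N(0,2)$, then $\EE\exp\big(\theta[p(D-Y)-p(D)]+\theta'(\eta+e^{-D/2})\big)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Delta$ be the term in square brackets. Let $r=e^{-3D/2}$ in case (1) and $r=e^{-D/2}$ in case (2). We claim that
\begin{equation}\label{eq:drift}
\EE\Delta\le-cr\quad\text{and}\quad\EE[\Delta^2e^{|\Delta|}]\le Cr.
\end{equation}
Given this, $\EE e^{2\theta\Delta}\le1-c\theta r$ for small $\theta$. Since $\theta_0K=2$, we have $\EE e^{\theta_0\eta}\le1+C_*e^{-2D}$. By convexity, $\EE e^{2\theta'(\eta+r)}\le1+C\theta'r$ for small $\theta'$. The lemma then follows from the Cauchy--Schwarz inequality when $\theta'/\theta$ is small.

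In case (1), the second bound in \eqref{eq:drift} holds because $g$ is bounded and $g((D+Y)_+)\le Ce^{-3(D+Y)/4}$. For the first bound, let $q(s)=K_1+s-e^{-s/2}$ for $s\in\mathbb R$. Let $\widetilde q(s)=q(s)$ for $s\ge0$ and $\widetilde q(s)=q(0)e^s$ for $s<0$. Weighting by $e^{1-Y}$ turns $Y$ into a variable $W\sim N(0,2)$. Hence
\[
e\,\EE g((D+Y)_+)=e^{-D}\,\EE\widetilde q(D+W),\qquad\text{while}\qquad\EE q(D+W)=q(D)-(e^{1/4}-1)e^{-D/2}.
\]
It remains to check that $\EE(\widetilde q-q)(D+W)\le0$. This expectation is a positive multiple of
\[
\int_0^\infty\big[s+e^{s/2}-1-(K_1-1)(1-e^{-s})\big]e^{-s^2/4}e^{-sD/2}\,ds .
\]
Choose $K_1$ so that the integral is negative for $D=0$. The bracket is convex and vanishes at $0$, so it changes sign once, from negative to positive. Since $e^{-sD/2}$ is non-increasing in $s$, the integral is negative for all $D\ge0$.

In case (2), $p$ is concave, with $p''(s)=-e^{-s/2}/4$ for $s>0$. So $\Delta+Yp'(D)$ is always non-positive, and it is at most $-ce^{-D/2}$ when $-Y\in[1,2]$. This gives the first bound. The second follows from $|\Delta|\le|Y|\min\{1,e^{(|Y|-D)/2}\}$.
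\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:root}]
\emph{Step 1. Along the ray above the root.} Fix a root and work under $\PP_{N,x_0}$. A superscript $0$ denotes evaluation at $x_0$. For $n\le N$, the variable $D^0_n=V^0_n-\ell(n)$ is a function of $Y^0_{n+1},\dots,Y^0_N$. We reveal the layers in the order $N,N-1,\dots,1$ and apply Lemma~\ref{lem:step}(2). By Markov's inequality, with probability at least $1-e^{-17J}$,
\begin{equation}\label{eq:S1}
\sum_{n=1}^N\Big(\theta[p(D_n^0-Y_n^0)-p(D_n^0)]+\theta'(\eta_n^0+e^{-D_n^0/2})\Big)\le17J .
\end{equation}

\emph{Step 2. Away from the ray.} Let $\mathcal G_n$ be generated by $Y_1,\dots,Y_n$ and $Y^0_1,\dots,Y^0_N$. Then $D_n$ is $\mathcal G_n$-measurable. Set
\[
\zeta_n(x)=\mathbf 1_{\{n>a(x)\}}\Big(\theta[e\,g(D_n(x))-g(D_{n-1}(x))]+\theta'\eta_n(x)\Big).
\]
Given $\mathcal G_{n-1}$, the variable $\zeta_n(x)$ depends only on $Y_n$ within distance $e^{-n}$ of $x$. If $n>a(x)$, then either $n>N$ or $|x-x_0|\ge e^{1-n}$. So the restriction of $Y_n$ to the union of these neighborhoods is independent of $\mathcal G_{n-1}$ and has the same law as under $\PP$. By \eqref{eq:rec} and Lemma~\ref{lem:step}(1), $\EE_{N,x_0}[e^{\zeta_n(x)}\,|\,\mathcal G_{n-1}]\le1$.

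Let $M=\max\{1,\lfloor e^n/3\rfloor\}$. For each $x$, the variables $\zeta_n(x+j/M)$, $0\le j<M$, are conditionally independent. Averaging over $x$ and using Jensen's inequality, we get
\[
\EE_{N,x_0}\Big[\exp\Big(M\int_\TT\zeta_n\,dx\Big)\,\Big|\,\mathcal G_{n-1}\Big]\le1 .
\]
By Jensen's inequality again, $M$ may be replaced here by the smaller number $e^{n-1}/3$. The maximal inequality for non-negative supermartingales now shows that, with probability at least $1-e^{-17J}$,
\begin{equation}\label{eq:S2}
\sum_{n=1}^me^{n-1}\int_\TT\zeta_n\,dx\le51J\quad\text{for all}\quad m\in\NN.
\end{equation}

\emph{Step 3. Choice of the root.} Call a root \emph{bad} if $N<e^{13J}$, $V_N(x_0)\le3J$, and \eqref{eq:S1} or \eqref{eq:S2} fails. We have
\[
e^N\,\PP[(N,x_0)\text{ is bad}]\le e^{3J}\,\PP_{N,x_0}[(N,x_0)\text{ is bad}]\le2e^{-14J}.
\]
So the set of bad roots has expected $\sigma$-measure at most $2e^{-J}$. A.s.\ for all large $J$, its measure is less than $1$.

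Given $x_*$, let $N$ be the largest integer with $V_N(x_*)\le2J$. For large $J$ we have $1\le N<e^{13J}$, by \eqref{eq:horizon}. Apply Lemma~\ref{lem:crude} with $v=14J$. At generation $N+1$ it gives $V_N(x_*)\ge3J/2$. At generation $N$ it then gives $J\le V_N\le3J$ within distance $e^{-N}$ of $x_*$.

The roots $(N,x_0)$ with $|x_0-x_*|\le e^{-N}$ have total $\sigma$-measure $2$, so one of them satisfies \eqref{eq:S1} and \eqref{eq:S2}. For this root $t(x_*)=N$, and hence
\[
f(x_*)=\min\Big\{V_N(x_0),\min_{n\ge N}V_n(x_*)\Big\}\ge J .
\]

\emph{Step 4. Proof of \eqref{eq:summed}.} For $n\le N$ we have $D^0_{n-1}=(D^0_n-Y^0_n)_+$ and $\ell(n)-\ell(n-1)=(Y^0_n-D^0_n)_+$. Therefore
\[
p(D^0_n-Y^0_n)=p(D^0_{n-1})-\tfrac12(\ell(n)-\ell(n-1)).
\]
By Theorem~\ref{thm:gmc}(2), $\ell(N)-\ell(0)\le4J$ for large $J$. The brackets in \eqref{eq:S1} thus telescope to at least $-2J$, and so
\begin{equation}\label{eq:ray1}
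\sum_{n=1}^N(\eta_n^0+e^{-D_n^0/2})\le CJ .
\end{equation}
In particular, $H^0_n>2$ for at most $CJ$ values of $n\le N$. For all other $n\le N$, Lemma~\ref{lem:det}(3) gives $G_n^0\le C\sqrt{1+D_n^0}$. It follows from \eqref{eq:ray1} that
\begin{equation}\label{eq:ray2}
\sum_{n=1}^N\exp\big(-\tfrac34(D_n^0-8G_n^0)_+\big)\le CJ .
\end{equation}

The set $\{x:a(x)\ge n\}$ has length at most $2e^{1-n}$. So \eqref{eq:ray2} and Lemma~\ref{lem:det}(2) give
\[
\int_\TT e^{a(x)}g(D_{a(x)}(x))\,dx\le CJ,\qquad\sigma(R\cap\{n\le a(x)\})\le CJ .
\]
The brackets in \eqref{eq:S2} also telescope. Using the first of these two bounds, we get for all $m\ge N$ that
\begin{equation}\label{eq:off}
\int_\TT e^mg(D_m)\,dx+\int_{\{a(x)<n\le m\}}\eta\,d\sigma\le CJ .
\end{equation}
By \eqref{eq:ray1} and \eqref{eq:off}, $\int\eta\,d\sigma\le CJ$. Summing a geometric series gives $\int(H-1)\,d\sigma\le CJ$.

If $(n,x)\in R$ and $n>a(x)$, then $D_{n-1}(x)\le\xi_n(x)$, and so $\eta_n(x)\ge1$ by \eqref{eq:xi}. Hence $\sigma(R)\le CJ$.

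Finally, for all large $m$,
\[
e^mg(D_m)\ge(V_m-f)e^{m-V_m+f}\ge\tfrac12e^fV_me^{m-V_m}.
\]
Theorem~\ref{thm:gmc}(1) and \eqref{eq:off} then give $\int e^fd\mu\le CJ$.
\end{proof}

\subsection{Bounding the energy in both parameterizations}\label{sec:energy}

\begin{proof}[Proof of Proposition~\ref{prop:test}]
By \eqref{eq:density}, the measures $\nu_2$ and $\mu$ are comparable and $\phi_{\nu_2}\circ\phi_\mu^{-1}$ is bi-Lipschitz. So it is enough to treat $\mu$. Fix $\varepsilon\in(0,1/10)$, let $J$ be large, let $x_*\in\TT$, and take the root given by Lemma~\ref{lem:root}.

\emph{Step 1. The Lebesgue parameterization.} By \eqref{eq:summed} and Lemma~\ref{lem:det}(4),
\begin{equation}\label{eq:G2}
\int_RG^2\,d\sigma\le CJ .
\end{equation}
Extend $f$ to the half-cylinder $\TT\times(0,\infty)$, which is conformally a punctured disk, as follows. The extension equals $f_n$ at height $e^{-n}$, is linear between these heights, and equals the constant $f_0$ above height $1$. The Dirichlet principle and Lemma~\ref{lem:det}(1),(5) give
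\begin{equation}\label{eq:Eleb}
\En(f)\le C\sum_{n\ge1}\int_\TT\big(e^{-n}|f_n'|^2+e^n|f_n-f_{n-1}|^2\big)dx\le C\int_RG^2d\sigma\le CJ .
\end{equation}

Let $n(x)$ be the largest $n$ with $(n,x)\in R$. By Lemma~\ref{lem:det}(5), $f'=0$ a.e.\ on the set where there is no such $n$, and a.e.\ elsewhere
\begin{equation}\label{eq:fprime}
|f'(x)|\le Ce^{n(x)}G_{n(x)}(x).
\end{equation}
In particular, the total variation of $f$ satisfies $\mathrm{TV}(f)\le CJ$.

If $(n,x)\in R$, then $n<e^{13J}$ by \eqref{eq:horizon}, and $V_n(x)\le3J+CG_n(x)$. Lemma~\ref{lem:crude} with $v=14J$ therefore shows that
\begin{equation}\label{eq:rough}
G_n(x)\le J\quad\text{and}\quad V_n(x)\le4J\quad\text{on }R.
\end{equation}
It follows that each $f_n$ is $CJe^n$-Lipschitz.

\emph{Step 2. Discarding levels.} Let $L=\lceil7\log J\rceil$ and
\[
B_0=\Big\{(n,y):\max_{n\le m\le n+L}H_m(y)>J^{2\varepsilon}\Big\}.
\]
By \eqref{eq:summed}, $\sigma(B_0)\le\sum_{d\ge0}e^{-d}\sigma(H>J^{2\varepsilon})\le CJ^{1-2\varepsilon}$. Let $B_1$ be the set of $(n,x)$ such that $\{y:(n,y)\in B_0\}$ occupies more than a quarter of the arc $\{|y-x|\le J^{-4}e^{-n}\}$. By Fubini's theorem, $\sigma(B_1)\le4\sigma(B_0)$.

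Let $E=\{x:(n(x),x)\in B_0\cup B_1\}$. By \eqref{eq:G2}, \eqref{eq:fprime} and the Cauchy--Schwarz inequality,
\[
|f(E)|\le\int_E|f'|\,dx\le CJ^{1-\varepsilon}.
\]
Choose a Borel set $\Lambda\subseteq[0,J]\setminus f(E)$ with $|\Lambda|\ge J/2$. Set
\[
\psi(s)=|\Lambda\cap(-\infty,s]|,\qquad U=\psi\circ f .
\]
Then $U'=\mathbf 1_\Lambda(f)f'$ a.e. Since $\psi$ is $1$-Lipschitz, $\En(U)+\mathrm{TV}(U)\le CJ$.

\emph{Step 3. Mass near the points where $U$ varies.} Let $w=J^{2\varepsilon}$. Suppose that $n=n(x)$ is defined and $f(x)\in\Lambda$. We claim that each of the two arcs $A'$ of length $J^{-4}e^{-n}$ with endpoint $x$ satisfies
\begin{equation}\label{eq:local}
\mu(A')>e^{-f(x)-w}.
\end{equation}
Since $(n,x)\in R\setminus B_0$, Lemma~\ref{lem:det}(4) gives $G_n(x)+D_n(x)\le CJ^\varepsilon$. By the Lipschitz bounds for $V_n$ and $f_n$, we have $D_n\le CJ^\varepsilon$ and $V_n\le f(x)+CJ^\varepsilon$ throughout $A'$.

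Since $(n,x)\notin B_1$, the points $y$ with $(n,y)\notin B_0$ occupy at least half of $A'$. For such a point, let $\Sigma=\sum_{m=n+1}^{n+L}G_m(y)$. Lemma~\ref{lem:det}(1),(3) give $\Sigma\le CL(J^\varepsilon+\sqrt\Sigma)$, and so $\Sigma\le CLJ^\varepsilon$. Hence $V_{n+L}\le f(x)+CLJ^\varepsilon$ on the cell of generation $n+L$ which contains $y$. The arc $A'$ contains at least $2J^3-2$ such cells. Lemma~\ref{lem:mass}(1) with $v=14J$ now yields \eqref{eq:local}.

Let $A$ be an arc with $\mu(A)\le e^{-\tau}$. If $x\in A$ is as above and $f(x)\le\tau-w$, then \eqref{eq:local} forces $|A|\le2J^{-4}e^{-n(x)}$. By \eqref{eq:fprime}, $|f'(x)|\le CJ^{\varepsilon-4}/|A|$ for a.e.\ such $x$. Integrating over $A$, we obtain
\begin{equation}\label{eq:osc1}
\operatorname{osc}_A\psi(f\wedge(\tau-w))\le J^{-3}.
\end{equation}
If $\tau\ge J^2$, we instead use \eqref{eq:rough} and Lemma~\ref{lem:mass}(2) with $v=\lfloor\tau/2\rfloor$. They give $|A|\le\exp(-n(x)-v^{1/5})$ for every $x\in A$ at which $n(x)$ is defined. Hence
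\begin{equation}\label{eq:osc2}
\operatorname{osc}_AU\le CJ\exp(-c\tau^{1/5})\quad\text{if}\quad\tau\ge J^2 .
\end{equation}

\emph{Step 4. The mass parameterization.} For a function $u$ on $\TT$, let $\Delta_\tau u(x)$ be its increment over the arc of $\mu$-mass $e^{-\tau}$ which starts at $x$. Set $I_\tau(u)=e^\tau\int|\Delta_\tau u|^2d\mu$. With $\tau_0=-\log(\mu(\TT)/2)$, we have
\begin{equation}\label{eq:I}
\En(U\circ\phi_\mu^{-1})\le C\int_{\tau_0}^\infty I_\tau(U)\,d\tau,\qquad I_\tau(u)\le\|\Delta_\tau u\|_\infty\,\mathrm{TV}(u).
\end{equation}
We may assume that $\tau_0\ge-J$. By \eqref{eq:osc2}, the range $\tau\ge J^2$ contributes at most $C$ to the integral.

For $\tau<J^2$, write $U=U_1+U_2+U_3$, where
\[
U_1=\psi(f\wedge(\tau-w)),\qquad U_3=\psi(f\vee(\tau+w))-\psi(\tau+w).
\]
We bound the three terms separately.
\begin{itemize}
\item By \eqref{eq:osc1} and \eqref{eq:I}, $I_\tau(U_1)\le CJ^{-2}$.
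\item We have $0\le U_2\le2w$, so $I_\tau(U_2)\le2w\int|f'|\mathbf 1_{\{|f-\tau|\le w\}}dx$. The integral of this bound over $\tau$ is at most $4w^2\,\mathrm{TV}(f)$.
\item We have $U_3^2\le(f-\tau-w)_+^2\le e^{f-\tau-w}$. So $I_\tau(U_3)\le CJe^{-w}$, by \eqref{eq:summed}.
\end{itemize}
Altogether,
\begin{equation}\label{eq:total}
\En(U)+\En(U\circ\phi_\mu^{-1})\le CJ^{1+4\varepsilon}.
\end{equation}

\emph{Step 5. Conclusion.} Let $A\ni x_*$ be an arc with $\mu(A)\le e^{-2J}$. We have $U(x_*)=|\Lambda|$. By \eqref{eq:osc1} with $\tau=2J$, it follows that $U\ge|\Lambda|-1$ on $A$. On the half-circle $\{|x-x_0|\ge1/4\}$ we have $t(x)\le2$, and so $U\le\max|V_2|$ there. This last bound does not depend on $J$.

Thus, for large $J$, the function $u=U/(|\Lambda|-1)$ is at least $1$ on $A$ and has mean at most $3/4$. By \eqref{eq:total}, its two energies add up to at most $CJ^{-1+4\varepsilon}$. To finish, take $4\varepsilon<1-\alpha$ and $J=\lfloor\frac12\log\delta^{-1}\rfloor$.
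\end{proof}

\subsection{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}\label{sec:end}
The remaining step is deterministic. Test functions are needed only for the limiting measure, which is why Corollary~\ref{cor:main} requires no further estimate.

\begin{proposition}\label{prop:det}
Let $\nu$ be a finite measure on $\TT$ without atoms which satisfies the conclusion of Proposition~\ref{prop:test}. Suppose that, for some $c_0,b>0$, we have $\nu(A)\ge c_0|A|^b$ for all arcs $A$.
\begin{enumerate}
\item The measure $\nu$ has a unique normalized welding $(\Gamma,F_+,F_-)$. The map $F_+$ satisfies \eqref{eq:modulus} for every $\alpha<1$, and $\Gamma$ is conformally removable.
\item Let $\lambda_n\to\nu$ weakly, with $\lambda_n(A)\ge c_0|A|^b$ for all $n$ and all arcs $A$. Suppose that each $\lambda_n$ has a normalized welding $(\Gamma_n,F_{+,n},F_{-,n})$ with $F_{+,n}$ H\"older continuous. Then $F_{\pm,n}-F_\pm\to0$ uniformly.
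\end{enumerate}
\end{proposition}

\begin{proof}
Sequences as in (2) exist. Indeed, the convolutions of $\nu$ with smooth mollifiers satisfy the same lower bound and define smooth diffeomorphisms. Their weldings are quasicircles, whose Riemann maps are H\"older continuous.

We will show that every sequence as in (2) has a subsequence which converges uniformly to a normalized welding of $\nu$ satisfying \eqref{eq:modulus} for all $\alpha<1$. By Theorem~\ref{thm:js}(1), the limiting curve is conformally removable. So the normalized welding is unique, and both claims follow.

\emph{Step 1. Transferring test functions.} Write $\phi_n=\phi_{\lambda_n}$. Then $\phi_n\to\phi_\nu$ and $\phi_n^{-1}\to\phi_\nu^{-1}$ uniformly. If $u$ is Lipschitz, the Fourier series of the logarithmic kernel gives
\[
\En(u\circ\phi_n^{-1})=\frac1{2\pi^2}\iint u'(x)u'(y)\log\frac1{|e^{2\pi i\phi_n(x)}-e^{2\pi i\phi_n(y)}|}\,dx\,dy,
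\]
and likewise for $\phi_\nu$. By the lower bound on masses, the logarithm is at most a constant times $1+\log(1/|x-y|)$ in absolute value, uniformly in $n$. By dominated convergence, $\En(u\circ\phi_n^{-1})\to\En(u\circ\phi_\nu^{-1})$.

Let $P_n(x)=F_{-,n}(e^{2\pi ix})$ parameterize $\Gamma_n$. Let $u_n$ be the continuous function on the sphere which is harmonic off $\Gamma_n$ and satisfies $u_n\circ P_n=u$. By Theorem~\ref{thm:js}(2), $u_n\in W^{1,2}_{\mathrm{loc}}(\mathbb C)$. By conformal invariance,
\begin{equation}\label{eq:dir}
\int_{\mathbb C}|\nabla u_n|^2\to2\pi\big(\En(u)+\En(u\circ\phi_\nu^{-1})\big).
\end{equation}

\emph{Step 2. Equicontinuity.} The Koebe growth theorem, applied to $1/F_{-,n}(1/z)$, gives $|F_{-,n}(z)|\le(|z|+1)^2/|z|$. Thus $\Gamma_n\subseteq\{|z|\le4\}$, and $|F_{-,n}^{-1}|\ge2$ on $\{|z|=8\}$.

Let $A$ be a closed arc with $\nu(A)\le\delta$, and let $u$ be as in \eqref{eq:test}. On $\{|z|\ge2\}$, the harmonic extension of $u$ to $\DD^*$ differs from $\int u$ by at most $\En(u)^{1/2}$. For small $\delta$ we therefore have $u_n\le7/8$ on $\{|z|=8\}$, while $u_n\ge1$ on $P_n(A)$.

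A continuum of diameter $d$ in $\{|z|\le4\}$ has capacity at least $c/\log(16/d)$ relative to $\{|z|=8\}$. So \eqref{eq:dir} gives
\begin{equation}\label{eq:diam}
\limsup_{n\to\infty}\operatorname{diam}P_n(A)\le16\exp\big(-c(\log\delta^{-1})^\alpha\big).
\end{equation}
For each $\delta$, we can cover $\TT$ by the interiors of finitely many such arcs. Hence $(P_n)$ is equicontinuous, and it converges uniformly along a subsequence to some $P$.

By the maximum principle, $F_{+,n}$ and $F_{-,n}(z)-z$ converge uniformly along this subsequence. The limiting maps $F_\pm$ satisfy \eqref{eq:weld} and the normalization, and $F_-$ is conformal. Since $\alpha<1$ is arbitrary in \eqref{eq:diam}, the bound \eqref{eq:modulus} holds on $\partial\DD$ for every $\alpha<1$. The Poisson formula extends this statement to $\overline\DD$.

\emph{Step 3. The limit is a Jordan curve.} Let $A,A'$ be disjoint closed arcs of positive length. Take a Lipschitz function $u$ which equals $1$ on $A$ and $0$ on $A'$. By \eqref{eq:dir}, the capacity between $P_n(A)$ and $P_n(A')$ stays bounded. Their diameters stay bounded below, since the conformal map $F_-$ is not constant on any boundary arc.

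The capacity between two such continua tends to infinity as their distance tends to zero. So $P(A)\cap P(A')=\emptyset$, and $P$ is injective. By the argument principle, $F_+$ and $F_-$ map conformally onto the interior and the exterior of the Jordan curve $P(\TT)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:gmc}(1), \eqref{eq:density}, Lemma~\ref{lem:poly} and Proposition~\ref{prop:test}, the measure $\nu_2$ a.s.\ satisfies the hypotheses of Proposition~\ref{prop:det}. Part (1) of that proposition gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $\gamma_n\uparrow2$ and $\lambda_n=(2-\gamma_n)^{-1}\nu_{\gamma_n}$. It is enough to prove convergence along a subsequence, so we may assume that $\lambda_n\to\nu_2$ weakly a.s. Let $d_n$ be the sum of the two suprema in the corollary at $\gamma=\gamma_n$, and let $T_n=\sup_A|A|^b/\lambda_n(A)$.

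By Theorem~\ref{thm:ajks} and Proposition~\ref{prop:det}(2), we have $d_n\mathbf 1_{\{T_n\le T\}}\to0$ a.s.\ for each $T<\infty$. By Lemma~\ref{lem:poly} and \eqref{eq:density}, the sequence $(T_n)$ is tight. Hence $d_n\to0$ in probability.
\end{proof}

\end{document}
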